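\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sk}{Sk}
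\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\tr}{tr}

\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}

\begin{document}

\title[Essential skeleta of Calabi--Yau fourfolds]{Essential skeleta of Calabi--Yau fourfolds and a conjecture of Kontsevich and Soibelman}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a maximal semistable degeneration of smooth complex projective fourfolds with trivial canonical bundle.
We prove that the essential skeleton of $X$ is a closed piecewise linear manifold.
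We deduce that it is homeomorphic to $S^4$ for strict Calabi--Yau fourfolds and to $\CC\PP^2$ for hyperk\"ahler fourfolds.
This settles, in dimension four, the conjecture of Kontsevich and Soibelman on the topological type of the skeleton.
In any dimension at least three, we show that the link of a vertex of the skeleton has no nontrivial connected finite covering.
\end{abstract}

\maketitle

\section{Introduction}

Let $(C,0)$ be a smooth pointed complex algebraic curve, and $X \to C\setminus\{0\}$ be a smooth projective family of connected $n$-folds with trivial canonical bundle.
After a finite base change, we may assume that $X$ has semistable reduction at $0$.
Then, after shrinking $C$, the family extends to a \emph{minimal dlt model} \cite{FUJINO}: a flat projective morphism $\XX \to C$ such that the special fiber $\XX_0$ is reduced, the pair $(\XX,\XX_0)$ is divisorially log terminal (dlt), and $K_\XX \sim 0$.
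Nicaise and Xu \cite{NX} identified the dual complex of $\XX_0$ with the \emph{essential skeleton} of Kontsevich--Soibelman \cite{KS06} and Musta\c{t}\u{a}--Nicaise \cite{MN}, and we denote this complex by $\Sk(X)$.
The degeneration is \emph{maximal} if $\dim \Sk(X) = n$.

For a maximal degeneration, $\Sk(X)$ is the expected base of the Strominger--Yau--Zaslow fibration of mirror symmetry.
The conjectural picture of Kontsevich and Soibelman \cite{KS01,KS06} (see also \cite{GW}) predicts its topological type in the following two cases:

\begin{enumerate}[(a)]
\item
Suppose that the fibers $X_s$ are \emph{strict Calabi--Yau}, that is, they are simply connected and $\HH^i(X_s,\OO_{X_s})=0$ for $0<i<n$.
Then $\Sk(X)$ should be homeomorphic to the sphere $S^n$.
For $n=2$, this follows from the work of Kulikov \cite{KULIKOV} and Persson--Pinkham \cite{PP}.
Nicaise and Xu \cite{NX} proved that $\Sk(X)$ is always a closed pseudo-manifold with the rational homology of $S^n$.
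Koll\'ar and Xu \cite[Proposition 8]{KX} proved the conjecture for $n \le 3$, and for $n=4$ under the additional hypothesis that the special fiber of a minimal model has simple normal crossings.

\smallskip
\item
Suppose that the fibers are \emph{hyperk\"ahler}, that is, irreducible holomorphic symplectic.
Then $\Sk(X)$ should be homeomorphic to $\CC\PP^{n/2}$.
Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} proved that it is simply connected and has the rational homology of $\CC\PP^{n/2}$.
Brown and Mazzon \cite{BM} obtained the homeomorphism for the degenerations of Hilbert schemes and generalized Kummer varieties that are induced by maximal degenerations of surfaces.
\end{enumerate}

We establish both predictions for $n=4$, with no condition on the singularities of the model or on the deformation type of the fibers.

\begin{headthm}[Theorem \ref{thm_fourfolds}]
\label{thmA}
Let $X$ be a maximal semistable degeneration of smooth projective fourfolds with trivial canonical bundle.
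\begin{enumerate}[\rm (i)]
\item $\Sk(X)$ is a closed connected orientable piecewise linear $4$-manifold.
\item If the fibers are strict Calabi--Yau, then $\Sk(X)$ is homeomorphic to $S^4$.
\item If the fibers are hyperk\"ahler, then $\Sk(X)$ is homeomorphic to $\CC\PP^2$.
\end{enumerate}
\end{headthm}

The new content of Theorem \ref{thmA} is part (i); the other two parts follow from it by Freedman's classification, as in \cite{KX}.
We do not claim that the homeomorphisms in (ii) and (iii) can be chosen piecewise linear, and we do not settle the conjecture for $n \ge 5$.

The difficulty in part (i) lies at the vertices.
The link of a vertex is the dual complex of a log Calabi--Yau pair $(D,\Delta_D)$, where $D$ is a component of $\XX_0$.
For $n=4$, Koll\'ar and Xu showed that such a dual complex is a finite quotient of $S^3$, and nontrivial quotients do occur for abstract pairs.
For instance, dividing $(\PP^1)^4$ and its toric boundary by the inversion of the torus produces $\mathbb{RP}^3$.
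Our next result says that such a pair never appears in a degeneration of smooth varieties.

\begin{headthm}[Theorem \ref{thm_links}]
\label{thmB}
Let $X$ be a maximal semistable degeneration of smooth projective $n$-folds with trivial canonical bundle, where $n \ge 3$.
Then the link of every vertex of $\Sk(X)$ is connected, and its fundamental group has no nontrivial finite quotient.
\end{headthm}

By a theorem of Koll\'ar and Xu, a finite covering of the link comes from a finite cover of $D$.
We arrange for this cover to be branched only in codimension at least three and away from $\Delta_D$.
A vanishing of local cohomology then lifts it flatly to all the infinitesimal neighborhoods of $D\setminus \Delta_D$ in $\XX$, and the lifted cover is unramified on the smooth generic fiber.
In Theorem \ref{thm_euler} we show that this forces $\chi(\OO)$ to be multiplicative, as it is for \'etale covers.
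Both $D$ and its cover are rationally connected, so the degree is one.
The lifting step is the one behind Schlessinger's rigidity theorem for quotient singularities \cite{SCHLESSINGER}.
Here the singularities of $D$ need not be quotient, isolated or rigid, and the Euler characteristic takes the place of rigidity.

\smallskip

Section \ref{sect_euler} contains the Euler characteristic formula.
Section \ref{sect_links} applies it to the components of a minimal dlt model and proves Theorem \ref{thmB}.
Section \ref{sect_fourfolds} treats fourfolds.
All varieties are defined over $\CC$.

\section{An Euler characteristic formula for covers of smoothable varieties}
\label{sect_euler}

The goal of this section is to compare the Euler characteristics of a projective variety and of a branched cover, when a neighborhood of the branch locus can be smoothed.
We work with the data below.

\begin{setup}
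\label{setup_euler}
Let $C$ be a smooth curve and $t$ be a regular function on $C$ whose divisor is a single reduced point $0$.
Let $\XX \to C$ be a flat morphism of finite type that is smooth over $C\setminus\{0\}$, and let $\XX_0 = V(t)$.
Let $D$ be a normal projective variety and $U \subset D$ be an open subset, together with an open immersion $U \hookrightarrow \XX_0$.
Let $Z \subset D$ be a closed subset of codimension at least $3$ that is contained in $U$.
Let $Y$ be a normal Cohen--Macaulay projective variety with an action of a finite group $G$ such that $D = Y/G$ and the quotient map $\pi: Y \to D$ is a $G$-torsor over $D\setminus Z$.

For $q \ge 1$, let $U_q$ be the open subscheme of $V(t^q) \subset \XX$ with underlying space $U$, and let $\fU$ be the formal scheme defined by the $U_q$.
For a sheaf of modules $\cF$ on $\fU$, we write $\cF[t] := \Ker(t : \cF \to \cF)$.
\end{setup}

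\begin{remark}
\label{rem_standard}
We will use four standard facts.
\begin{enumerate}[(i)]
\item
The $\OO_D$-module $\pi_*\OO_Y$ is maximal Cohen--Macaulay, and so the local cohomology sheaves $\mathcal{H}^i_Z(\pi_*\OO_Y)$ vanish for $i \le 2$.
As $\OO_D$ is a direct summand of $\pi_*\OO_Y$, the variety $D$ is Cohen--Macaulay.
\item
A $G$-torsor lifts uniquely along a nilpotent thickening \cite[Expos\'e I, Th\'eor\`eme 8.3]{SGA1}.
\item
Let $\cF$ be a coherent sheaf on some $U_q$ with support in $Z$.
Since $Z$ is proper, $\chi(\cF)$ is defined.
The exact sequence $0 \to \cF[t] \to \cF \xrightarrow{t} \cF \to \cF/t\cF \to 0$ gives $\chi(\cF[t]) = \chi(\cF/t\cF)$.
\item
Let $\cM$ be a coherent sheaf on $D$, and $\cG = \bigoplus_\nu \cG_\nu$ be a quasi-coherent graded module of finite type over $\Sym_{\OO_D}(\cM)$.
For $\nu \gg 0$, Serre's theorems for the projective morphism $\PP(\cM) \to D$ give $\chi(D,\cG_\nu) = \chi\big(\PP(\cM), \widetilde{\cG}(\nu)\big)$.
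Hence $\chi(D,\cG_\nu)$ agrees with a polynomial in $\nu$ for $\nu \gg 0$ \cite[Chapter I, \S 1]{KLEIMAN}.
\end{enumerate}
\end{remark}

The first step is to lift the cover across its branch locus (cf.\ \cite{SCHLESSINGER}).

\begin{lemma}
\label{lem_lift}
There is a coherent $\OO_\fU$-algebra $\cA$ with an action of $G$ such that $\cA[t]=0$ and $\cA/t\cA \cong (\pi_*\OO_Y)|_U$ equivariantly.
\end{lemma}
\begin{proof}
Let $j : U\setminus Z \hookrightarrow U$ be the inclusion.
The torsor defined by $\pi$ lifts to a compatible system of $G$-torsors over the schemes $U_q \setminus Z$.
Let $\cE_q$ be the corresponding locally free sheaves of algebras, and set $\cA_q := j_*\cE_q$.
Remark \ref{rem_standard}(i) gives
$$
\cA_1 = (\pi_*\OO_Y)|_U \qquad\text{and}\qquad R^1j_*\cE_1 \cong \mathcal{H}^2_Z(\cA_1) = 0.
$$
Since $\XX$ is flat over $C$, for all $q,r \ge 1$ we have an exact sequence
$$
0 \to \cE_q \xrightarrow{\;t^r\;} \cE_{q+r} \to \cE_r \to 0.
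$$
By induction, $R^1j_*\cE_q = 0$ for all $q$.
Thus the sequences
\begin{equation}
\label{eq_lift}
0 \to \cA_q \xrightarrow{\;t^r\;} \cA_{q+r} \to \cA_r \to 0
\end{equation}
are exact as well.
In particular, each $\cA_q$ is coherent on $U_q$ and all the transition maps are surjective.
The image of the first map in \eqref{eq_lift} is therefore $t^r\cA_{q+r}$, and so $\cA_{q+r}/t^r\cA_{q+r} \cong \cA_r$.
By \cite[Proposition II.9.6]{HARTSHORNE}, the sheaf $\cA := \varprojlim \cA_q$ is coherent on $\fU$ and $\cA/t\cA \cong \cA_1$.
Taking the inverse limit of \eqref{eq_lift} with $r=1$ shows that $\cA[t]=0$.
\end{proof}

By a \emph{chart} we mean an open subset $\Spf(R) \subset \fU$, where $R$ is the $t$-adic completion of the coordinate ring $S$ of an affine open subset of $\XX$ whose special fiber lies in $U$.
Finitely many charts cover $\fU$, and coherent sheaves on a chart correspond to finitely generated $R$-modules \cite[Theorem II.9.7]{HARTSHORNE}.
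The smoothness of the nearby fibers enters through the next lemma.

\begin{lemma}
\label{lem_torsor}
Let $\Spf(R)$ be a chart and $A$ be the finite $R$-algebra that corresponds to $\cA$.
Then $\Spec(A) \to \Spec(R)$ is a $G$-torsor outside the closed subset $Z \cap \Spec(R/tR)$.
\end{lemma}
\begin{proof}
The element $t$ lies in the Jacobson radical of $R$, and it is a nonzerodivisor on $R$ and on $A$.
By Remark \ref{rem_standard}(i), it follows that $R$ is Cohen--Macaulay and that $A$ is a maximal Cohen--Macaulay $R$-module.
Since $S$ is excellent, the map $S \to R$ is regular \cite[7.8.3(v)]{EGA}.
As $S[1/t]$ is a regular ring, so is $R[1/t]$.

Consider the map
$$
\gamma : A \otimes_R A \to \prod_{g \in G} A, \qquad a \otimes b \mapsto \big(a\, g(b)\big)_{g\in G}.
$$
The cover is a $G$-torsor precisely over the open set where $A$ is locally free of rank $|G|$ and $\gamma$ is bijective.
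Let $T \subset \Spec(R)$ be the complement of this open set.
If a prime $\qq$ contains $t$ and is not in $Z$, then $(A/tA)_\qq$ is a $G$-torsor over $(R/tR)_\qq$.
Since $t$ is a nonzerodivisor on $A$, the module $A_\qq$ is free of rank $|G|$, and $\gamma_\qq$ is bijective by Nakayama's lemma.
Hence $T \cap V(t) \subset Z$, and it remains to prove that $T \subset V(t)$.

Suppose that $T$ has a generic point $\pp$ with $t \notin \pp$.
The ideal $\pp + tR$ is proper, and we choose a prime $\qq$ minimal over it.
Then $\qq \in Z$, so $\dim R_\qq \ge 4$, while $\dim R_\qq/\pp R_\qq = 1$.
Since $R_\qq$ is Cohen--Macaulay, we get $\dim R_\pp \ge 3$.
The local ring $R_\pp$ is regular, so $A_\pp$ is free by the Auslander--Buchsbaum formula.
By the choice of $\pp$, the cover is a $G$-torsor over the punctured spectrum of $R_\pp$.
Thus $A_\pp$ has rank $|G|$, and $\gamma_\pp$ is a map between free modules of the same rank whose determinant is invertible on the punctured spectrum.
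Krull's principal ideal theorem shows that this determinant is a unit.
This contradicts $\pp \in T$.
\end{proof}

Only the open subset $U$ is being deformed, so the invariance of Euler characteristics in proper flat families does not apply.
We replace it by a comparison with a symmetric algebra.

\begin{theorem}
\label{thm_euler}
Assume Setup \ref{setup_euler}.
Then $\chi(Y,\OO_Y) = |G| \cdot \chi(D,\OO_D)$.
\end{theorem}
\begin{proof}
Let $g \in G$ be an element of order $m \ge 2$, and fix a primitive $m$-th root of unity $\zeta$.
For $\nu \in \ZZ$, let $\cM_\nu \subset \pi_*\OO_Y$ and $\cL_\nu \subset \cA$ be the eigensheaves on which $g$ acts by $\zeta^\nu$.
They depend only on $\nu$ modulo $m$, and $\cL_\nu/t\cL_\nu \cong \cM_\nu|_U$.
We claim that $\chi(\cM_\nu)$ is independent of $\nu$.

For $\nu \ge 0$, set $\cS_\nu := \Sym^\nu_{\cL_0}(\cL_1)$ and consider the multiplication maps
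$$
\varphi_\nu : \cS_\nu \to \cL_\nu \quad\text{on } \fU
\qquad\text{and}\qquad
\psi_\nu : \Sym^\nu_{\cM_0}(\cM_1) \to \cM_\nu \quad\text{on } D.
$$
The reduction of $\varphi_\nu$ modulo $t$ is $\psi_\nu|_U$.
A $G$-torsor is a $\langle g\rangle$-torsor over its quotient by $\langle g\rangle$.
For such a torsor the first eigensheaf is invertible on the quotient, and the multiplication maps are isomorphisms.
Hence $\psi_\nu$ is an isomorphism over $D\setminus Z$.
Likewise, by Lemma \ref{lem_torsor}, the coherent sheaves $\cK := \Ker(\varphi_\nu)$ and $\cC := \Coker(\varphi_\nu)$ are supported in $Z$ and are annihilated by a power of $t$.

Let $\cI \subset \cL_\nu$ be the image of $\varphi_\nu$.
Since $\cL_\nu[t]=0$, we have $\cI[t]=0$ and $\cK[t] = \cS_\nu[t]$, and the sequences
$$
0 \to \cK/t\cK \to \cS_\nu/t\cS_\nu \to \cI/t\cI \to 0,
\qquad
0 \to \cC[t] \to \cI/t\cI \to \cL_\nu/t\cL_\nu \to \cC/t\cC \to 0
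$$
are exact.
So $\Ker(\psi_\nu)$ is an extension of $\cC[t]$ by $\cK/t\cK$, and $\Coker(\psi_\nu) \cong \cC/t\cC$.
Applying Remark \ref{rem_standard}(iii) to $\cK$ and to $\cC$, we obtain
$$
\chi(\Ker \psi_\nu) - \chi(\Coker \psi_\nu) = \chi(\cK/t\cK) + \chi(\cC[t]) - \chi(\cC/t\cC) = \chi(\cS_\nu[t]).
$$
Equivalently,
\begin{equation}
\label{eq_chi}
\chi(\cM_\nu) = \chi\big(\Sym^\nu_{\cM_0}(\cM_1)\big) - \chi\big(\cS_\nu[t]\big).
\end{equation}

As $\cM_0$ is coherent, $\Sym_{\cM_0}(\cM_1)$ is a graded module of finite type over $\Sym_{\OO_D}(\cM_1)$.
On a chart, $\bigoplus_\nu \cS_\nu$ corresponds to a finitely generated $R$-algebra, and $\bigoplus_\nu \cS_\nu[t]$ corresponds to the annihilator of $t$ in this Noetherian ring.
This annihilator is a finitely generated ideal on which $t$ acts as zero.
It follows that $\bigoplus_\nu \cS_\nu[t]$, which is supported in $Z$ and which we extend by zero to $D$, is also a graded module of finite type over $\Sym_{\OO_D}(\cM_1)$.
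By Remark \ref{rem_standard}(iv), the right-hand side of \eqref{eq_chi} agrees with a polynomial for $\nu \gg 0$.
The left-hand side is periodic in $\nu$.
Hence it is constant, which proves the claim.

Consequently, every $g \neq 1$ satisfies
$$
\sum_i (-1)^i \tr\big(g \mid \HH^i(Y,\OO_Y)\big) = \sum_{\nu=0}^{m-1} \zeta^\nu \chi(\cM_\nu) = 0.
$$
Since $\HH^i(D,\OO_D) = \HH^i(Y,\OO_Y)^G$, averaging over $G$ gives $\chi(D,\OO_D) = \chi(Y,\OO_Y)/|G|$.
\end{proof}

\begin{remark}
The bound on the codimension of $Z$ cannot be lowered.
A Kummer quartic $D = Y/\{\pm1\}$ is smoothable, but $\chi(Y,\OO_Y)=0$ and $\chi(D,\OO_D)=2$.
\end{remark}

\section{Links in the dual complex of a minimal model}
\label{sect_links}

Here we apply Theorem \ref{thm_euler} to the components of the special fiber of a minimal dlt model.

Let $(W,\Delta)$ be a dlt pair with $\Delta$ reduced.
Its \emph{strata} are the connected components of the intersections of components of $\Delta$.
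They are normal and irreducible of the expected codimension, and they are exactly the log canonical centers of the pair \cite[Theorem 4.16]{KOLLAR}.
The pair has simple normal crossings at the generic point of each stratum.
The \emph{dual complex} $\DD(\Delta)$ is the regular cell complex with one $k$-simplex for each stratum of codimension $k+1$ (see \cite{DFKX}).

\begin{definition}
A \emph{maximal pair} is a projective dlt pair $(W,\Delta)$ with $W$ irreducible, $\Delta$ reduced and $K_W+\Delta \sim 0$, which has a zero-dimensional stratum.
\end{definition}

\begin{setup}
\label{setup_model}
Let $\XX \to C$ be a minimal dlt model of a maximal degeneration $X$ of smooth projective $n$-folds with trivial canonical bundle, so that $\Sk(X) = \DD(\XX_0)$.
We shrink $C$ so that the point $0$ is the divisor of a regular function $t$.
For a stratum $W$ of $(\XX,\XX_0)$, let $\Delta_W$ be the union of the strata properly contained in $W$.
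\end{setup}

A finite surjective morphism of normal varieties is \emph{quasi-\'etale} if it is \'etale in codimension one.
By purity of the branch locus, it is then \'etale over the smooth locus of the target.

\begin{remark}
\label{rem_pairs}
We collect some known properties of maximal pairs.
\begin{enumerate}[(i)]
\item
If $(W,\Delta)$ is a maximal pair, then $W$ has rational singularities \cite[Theorem 5.22]{KM} and is rationally connected \cite[Proposition 19]{KX}.
Hence $W$ is Cohen--Macaulay and $\HH^i(W,\OO_W)=0$ for $i>0$.
In particular, $\chi(W,\OO_W)=1$.
\item
In Setup \ref{setup_model}, $(W,\Delta_W)$ is a maximal pair for every stratum $W$ of positive dimension, and its strata are those of $(\XX,\XX_0)$ that are properly contained in $W$.
This is dlt adjunction \cite[Theorem 4.19]{KOLLAR}.
The different has integer coefficients because $K_\XX+\XX_0 \sim 0$ is Cartier.
There is a zero-dimensional stratum in $W$ because all the minimal strata of $(\XX,\XX_0)$ have the same dimension \cite[Theorem 4.40]{KOLLAR}.
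It follows that $\DD(\Delta_W)$ is the link of the simplex of $W$, both in $\DD(\XX_0)$ and in $\DD(\Delta_{W'})$ for any larger stratum $W'$.
\item
If $(W,\Delta)$ is a maximal pair and $\pi : Y \to W$ is quasi-\'etale with $Y$ irreducible, then $(Y,\pi^{-1}\Delta)$ is a maximal pair.
Indeed, $K_Y+\pi^{-1}\Delta = \pi^*(K_W+\Delta)$.
By \cite[Proposition 5.20]{KM} and its proof, this pair is log canonical and its log canonical centers map onto those of $(W,\Delta)$.
At their generic points $\pi$ is \'etale, and so the pair has simple normal crossings there.
\end{enumerate}
\end{remark}

The rational cohomology of the complexes involved is known (cf.\ \cite{NX,KX,KLSV}).
We include the short computation.

\begin{lemma}
\label{lem_cohomology}
\begin{enumerate}[\rm (i)]
\item If $(W,\Delta)$ is a maximal pair of dimension $d$, then $\DD(\Delta)$ has the rational cohomology of $S^{d-1}$.
\item In Setup \ref{setup_model}, we have $\dim \HH^i(\Sk(X),\CC) = \dim \HH^i(X_s,\OO_{X_s})$ for all $i$ and all $s \neq 0$.
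\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ denote $\Delta$ in part (i) and $\XX_0$ in part (ii).
By adjunction, as in Remark \ref{rem_pairs}(ii), each stratum $V$ of $E$ is a point or underlies a maximal pair, so $\HH^q(V,\OO_V)=0$ for $q>0$.
The projective scheme $E$ and its strata are Du Bois \cite[Theorem 1.4]{KK}.
Thus, for each of them, the cohomology of the structure sheaf is the piece $\mathrm{Gr}^0_F$ of the singular cohomology.
We apply $\mathrm{Gr}_F^0$ to the Mayer--Vietoris spectral sequence of the covering of $E$ by its components.
Only the row $q=0$ is left, and it is the cochain complex of $\DD(E)$.
Therefore
$$
\HH^i(E,\OO_E) \cong \HH^i(\DD(E),\CC) \quad\text{for all } i.
$$
In part (i), the ideal sheaf of $\Delta$ is isomorphic to $\omega_W$.
By Serre duality, $\HH^i(W,\omega_W)$ vanishes for $i \ne d$ and is one-dimensional for $i=d$.
The sequence $0 \to \omega_W \to \OO_W \to \OO_\Delta \to 0$ now gives the assertion.
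In part (ii), all the fibers of $\XX\to C$ are Du Bois, so the dimensions of $\HH^i(\XX_s,\OO_{\XX_s})$ are independent of $s \in C$ \cite[Th\'eor\`eme 4.6]{DUBOIS}.
\end{proof}

Our source of covers is the following theorem, in which $\widehat{\pi}_1$ denotes the profinite completion of the fundamental group.
We state it only for the pairs that we need.

\begin{theorem}[{Koll\'ar--Xu \cite[Theorem 2]{KX}}]
\label{thm_KX}
Let $(W,\Delta)$ be a maximal pair of dimension at least $3$.
Then $\widehat{\pi}_1(\DD(\Delta))$ is finite, and there is a quasi-\'etale morphism $\pi : \widetilde{W} \to W$ such that $\DD(\pi^{-1}\Delta) \to \DD(\Delta)$ is the connected covering that corresponds to this finite group.
\end{theorem}

A quasi-\'etale morphism may be branched in codimension two, and this is not allowed in Theorem \ref{thm_euler}.
We avoid it by applying Theorem \ref{thm_KX} on a partial resolution.

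\begin{proposition}
\label{prop_cover}
Let $(D,\Delta)$ be a maximal pair of dimension at least $3$, and $e$ be the order of $\widehat{\pi}_1(\DD(\Delta))$.
Then there are a finite surjective morphism $\pi : \widetilde{D} \to D$ of degree $e$, with $\widetilde{D}$ normal and irreducible, and a closed subset $Z \subset D$ such that
\begin{enumerate}[\rm (i)]
\item $\pi$ is \'etale over $D\setminus Z$,
\item $Z \cap \Delta = \emptyset$, and
\item $Z$ has codimension at least $3$ in $D$.
\end{enumerate}
\end{proposition}
\begin{proof}
The open subset $U := D\setminus\Delta$ is log terminal with $K_U \sim 0$, so it has canonical singularities.
Let $\Sigma_1,\ldots,\Sigma_k$ be the closures in $D$ of the codimension two components of $\Sing(U)$.
At the generic point of $\Sigma_i$ the variety $D$ has a Du Val singularity.
The minimal resolutions of these singularities define finitely many divisors over $D$, all of discrepancy zero.
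Their centers $\Sigma_i$ contain no stratum, because $D$ is smooth at the generic points of the strata.
Since $(D,\Delta)$ is dlt, $D$ carries a klt boundary \cite[Proposition 2.43]{KM}.
By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism $\rho : D' \to D$ from a normal variety whose exceptional divisors are exactly these.

Let $\Delta'$ be the strict transform of $\Delta$, so that $K_{D'}+\Delta' = \rho^*(K_D+\Delta) \sim 0$.
Over the smooth locus of $D$, the morphism $\rho$ has no exceptional divisor and is therefore an isomorphism.
Hence $(D',\Delta')$ is a maximal pair and $\DD(\Delta') = \DD(\Delta)$.
Let $\pi' : \widetilde{D}' \to D'$ be the morphism given by Theorem \ref{thm_KX}; its source is irreducible, since the associated dual complex is connected.
Let $\pi : \widetilde{D} \to D$ be the normalization of $D$ in the function field of $\widetilde{D}'$, and let $Z \subset D$ be its branch locus.

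The morphisms $\pi$ and $\pi'$ agree over the smooth locus of $D$.
Thus $Z \subset \Sing(D)$, and $(\widetilde{D},\pi^{-1}\Delta)$ is a maximal pair by Remark \ref{rem_pairs}(iii).
The generic points of all the strata lie over the smooth locus of $D$, so $\DD(\pi^{-1}\Delta) \to \DD(\Delta)$ is a covering of degree $e$.
Counting the points over a zero-dimensional stratum, we find that $\deg(\pi)=e$.

(ii)
Let $V$ be a component of $\Delta$.
Exactly $e$ components of $\pi^{-1}\Delta$ lie over $V$, and each of them maps onto $V$.
If two of them met, their intersection would contain a stratum.
At the generic point of this stratum $\pi$ is \'etale, and $V$ is smooth at its image, so $\pi^{-1}(V)$ would be smooth at a point lying on two of its components.
Hence the $e$ components are pairwise disjoint, and every point of $V$ has $e$ distinct preimages.
At each of these preimages $\pi$ has local degree one.
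As $D$ is normal, $\pi$ is a local analytic isomorphism there, and so $Z \cap V = \emptyset$.

(iii)
We now know that $Z \subset \Sing(U)$, and we have to show that $Z$ contains none of the $\Sigma_i$.
A general point of $\Sigma_i$ has an analytic neighborhood $N$ that is the product of a polydisc and a contractible neighborhood of a Du Val singularity, and $\rho^{-1}(N)$ is the product of the polydisc and the minimal resolution.
The manifold $\rho^{-1}(N)$ retracts onto a tree of rational curves, so it is simply connected.
The morphism $\pi'$ is \'etale over this manifold, and hence it is a trivial covering over it.
Thus $\pi$ is a trivial covering over the smooth locus of $N$.
By normality it is trivial over $N$, and so $\Sigma_i \not\subset Z$.
\end{proof}

\begin{theorem}
\label{thm_links}
Assume Setup \ref{setup_model} with $n \ge 3$, and let $D$ be a component of $\XX_0$.
Then the link $\DD(\Delta_D)$ of the corresponding vertex of $\Sk(X)$ is connected, and $\widehat{\pi}_1(\DD(\Delta_D))$ is trivial.
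\end{theorem}
\begin{proof}
The link is connected by Lemma \ref{lem_cohomology}(i).
Let $e$ be the order of $\widehat{\pi}_1(\DD(\Delta_D))$, and take $\widetilde{D} \to D$ and $Z$ as in Proposition \ref{prop_cover}.
Let $\pi: Y \to D$ be the normalization of $D$ in a Galois closure of $\CC(\widetilde{D})/\CC(D)$, and let $G$ be the Galois group.
Then $|G| \ge e$, and $\pi$ is a $G$-torsor over $D\setminus Z$.
By Remark \ref{rem_pairs}, both $D$ and $Y$ underlie maximal pairs.
In particular, $Y$ is Cohen--Macaulay and $\chi(Y,\OO_Y) = \chi(D,\OO_D) = 1$.

The set $U := D\setminus \Delta_D$ is the complement in $\XX_0$ of the other components.
Since $\XX_0$ is reduced, $U$ is an open subscheme of $\XX_0$, and it contains $Z$.
We are therefore in Setup \ref{setup_euler}, and Theorem \ref{thm_euler} gives
$$
1 = \chi(Y,\OO_Y) = |G|\cdot\chi(D,\OO_D) = |G|.
$$
Hence $e=1$.
\end{proof}

\section{The Kontsevich--Soibelman conjecture for fourfolds}
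\label{sect_fourfolds}

We now specialize to $n=4$, where the links are manifolds of dimension at most three and are recognized by their fundamental groups.
We also need the known fact that simple connectivity passes from the fibers to the skeleton (see \cite{KX,KLSV}).

\begin{lemma}
\label{lem_pi1}
Assume Setup \ref{setup_model}.
If the fibers $X_s$ are simply connected, then so is $\Sk(X)$.
\end{lemma}
\begin{proof}
Let $N \subset \XX$ be the preimage of a small disc around $0$; it deformation retracts onto $\XX_0$.
Since $N$ is normal, $\pi_1(N\setminus \XX_0) \to \pi_1(N)$ is surjective.
The space $N\setminus\XX_0$ is a fiber bundle over the punctured disc with simply connected fibers, so its fundamental group is generated by any loop that winds once around $0$.
As $\XX_0$ is reduced, there is a local section through a smooth point of $\XX_0$, and it provides such a loop that is contractible in $N$.
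Hence $\XX_0$ is simply connected.
The covering of $\XX_0$ by its components defines a map $\XX_0 \to \DD(\XX_0)$ up to homotopy.
This map is surjective on fundamental groups, because the strata are connected and so every edge path lifts.
\end{proof}

\begin{theorem}
\label{thm_fourfolds}
Assume Setup \ref{setup_model} with $n=4$.
\begin{enumerate}[\rm (i)]
\item $\Sk(X)$ is a closed connected orientable piecewise linear $4$-manifold.
\item If the fibers $X_s$ are strict Calabi--Yau, then $\Sk(X)$ is homeomorphic to $S^4$.
\item If the fibers $X_s$ are hyperk\"ahler, then $\Sk(X)$ is homeomorphic to $\CC\PP^2$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i)
Let $W$ be a stratum of dimension $d$, where $1 \le d \le 4$.
We prove by induction on $d$ that $\DD(\Delta_W)$ is a piecewise linear sphere of dimension $d-1$.
By Remark \ref{rem_pairs}(ii) and the induction hypothesis, the links of all its simplices are spheres of the appropriate dimension.
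Hence $\DD(\Delta_W)$ is a closed piecewise linear manifold of dimension $d-1$, and by Lemma \ref{lem_cohomology}(i) it has the rational cohomology of $S^{d-1}$.
For $d \le 3$, this already implies that it is a sphere.

For $d=4$, it is a closed connected $3$-manifold whose fundamental group has no nontrivial finite quotient, by Theorem \ref{thm_links}.
Fundamental groups of closed $3$-manifolds are residually finite, by Hempel's theorem \cite{HEMPEL} and Perelman's proof of the geometrization conjecture \cite{MT}.
So $\DD(\Delta_W)$ is simply connected, and it is homeomorphic to $S^3$ by the Poincar\'e conjecture, also proved by Perelman.
The piecewise linear structure of a $3$-manifold is unique \cite{MOISE}, and the induction is complete.

Thus all the links in $\Sk(X)$ are piecewise linear spheres, and $\Sk(X)$ is a closed piecewise linear $4$-manifold.
Lemma \ref{lem_cohomology}(ii) gives $b_0(\Sk(X)) = b_4(\Sk(X)) = 1$, so it is connected and orientable.

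(ii) and (iii)
In both cases $\Sk(X)$ is simply connected by Lemma \ref{lem_pi1}.
Therefore $\HH^2(\Sk(X),\ZZ)$ is a unimodular lattice, and by Lemma \ref{lem_cohomology}(ii) its rank is $\dim \HH^2(X_s,\OO_{X_s})$.
This rank is $0$ for strict Calabi--Yau fibers and $1$ for hyperk\"ahler fibers.
For a suitable orientation, the intersection form is then that of $S^4$ or of $\CC\PP^2$, respectively.
The Kirby--Siebenmann invariant vanishes, since $\Sk(X)$ is piecewise linear.
By Freedman's theorem \cite[Theorem 1.5]{FREEDMAN}, these two invariants determine a closed simply connected $4$-manifold up to homeomorphism.
\end{proof}

\begin{remark}
Part (i) depends on the smoothness of the fibers.
Let $E$ be a semistable family of elliptic curves with nodal special fiber, so that $\Sk(E)$ is a circle.
The fibers of $E^4/\{\pm 1\}$ have terminal singularities and trivial canonical bundle.
The skeleton of this family is $(S^1)^4/\{\pm1\}$, which has sixteen points with link $\mathbb{RP}^3$.
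\end{remark}

\end{document}
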